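\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Tr}{\mathsf T}
\newcommand{\Cov}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\Wick}[1]{{:}#1{:}}

\begin{document}
\title{The parabolic Anderson model with exclusion interaction on $\Z^3$:\\ fundamental solution, moments and survival rate}
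\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\Delta u-\eps\xi u$ on the whole lattice $\Z^3$, where $\xi$ is the stationary symmetric simple exclusion process. As $\eps\to0$, its rescaled and renormalised fundamental solution converges in law, together with all its moments. This removes the restrictions to a torus and to H\"older initial data from a theorem of Erhard and Hairer, and proves the survival asymptotics that they stated conditionally. We compute all the divergent constants. We also show that the scaling limit commutes with the limit of large times, which gives the quenched survival rate of a walk among exclusion traps up to an error $o(\eps^4)$. The proof bounds the first four Taylor coefficients of a Feynman--Kac semigroup in operator norm and deduces the others from the semigroup property.
\end{abstract}

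\tableofcontents

\section{Introduction}

The parabolic Anderson model with coupling constant $\eps\in\R$ is the equation
\begin{equation}\label{e:PAM}
\partial_tu(t,x)=\Delta u(t,x)-\eps\,\xi_t(x)u(t,x),\qquad x\in\Z^3,
\end{equation}
where $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$. We take for $(\xi_t)_{t\in\R}$ the stationary symmetric simple exclusion process. Its law at a fixed time is the Bernoulli product measure $\nu$ of density $\rho\in(0,1)$, and each bond exchanges the states of its endpoints at rate one. These exchanges generate random permutations of $\Z^3$, called the stirring process. We write $\chi=\rho(1-\rho)$ and $\bar\xi=\xi-\rho$.

If $X$ is the walk with generator $\Delta$, the fundamental solution of \eqref{e:PAM} and its total mass are
\[
u^\eps_{s,t}(x,y)=\mathbf E\Big[e^{-\eps\int_s^t\xi_r(X_r)\,dr}\,\one_{X_t=y}\Bigm|X_s=x\Big],\qquad P^\eps(t)=\sum_yu^\eps_{0,t}(0,y).
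\]
For $\eps>0$, $P^\eps(t)$ is the probability, given $\xi$, that a walk killed at rate $\eps$ on occupied sites is alive at time $t$.

By \cite{Rav92}, the field $n^{3/2}\bar\xi_{n^2t}(nx)$ converges in law, in the Skorokhod space of $\mathcal S'(\R^3)$-valued paths, to the centred Gaussian field $Y$ with covariance
\[
\E\, Y_t(x)Y_s(y)=\chi\,(4\pi|t-s|)^{-3/2}e^{-|x-y|^2/4|t-s|}.
\]
At the length scale $\eps^{-2}$, equation \eqref{e:PAM} is therefore a discretisation of the singular equation $\partial_tu=\Delta u-Yu$. Erhard and Hairer \cite{EH24} proved convergence in law after renormalisation, on a torus and for H\"older initial data. Erhard, Hairer and Xu \cite{EHX24} did the same on the two-dimensional torus. These results do not cover $u^\eps$. In \cite[Sec.~1]{EH24}, the asymptotics of the killed walk on $\Z^3$ are stated under the hypothesis that both restrictions can be removed.

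Our first result removes them. Let $p_t$ be the transition kernel of $X$, and put
\[
G=\int_0^\infty p_{2t}(0)\,dt,\qquad \gamma=\frac{2\pi-3\sqrt3}{192\pi^3}.
\]
With the finite constant $c_\star=c_\star(\rho)$ of Proposition~\ref{p:const}, set
\begin{equation}\label{e:c}
c(\eps)=-\rho\eps+\chi G\eps^2-\chi(1-2\rho)G^2\eps^3+\gamma\chi^2\eps^4\log\frac1{|\eps|}+c_\star\eps^4 .
\end{equation}
With $n=\lfloor\eps^{-2}\rfloor$, define
\[
\cZ^\eps_{s,t}(x,y)=n^3e^{-c(\eps)n^2(t-s)}\,u^\eps_{n^2s,n^2t}(nx,ny),\qquad x,y\in n^{-1}\Z^3,
\]
and interpolate multilinearly in $x$ and $y$. This is a random function on $\mathcal O=\{s<t\}\times\R^3\times\R^3$. H\"older spaces always refer to the parabolic metric.

\begin{theorem}\label{t:main}
As $\eps\to0$, with either sign, $\cZ^\eps$ converges in law in $C^\eta_{\rm loc}(\mathcal O)$, for every $\eta<\frac12$, to a field $Z$. All joint moments converge. For all $p,K\ge1$ there is $C$ such that, for small $\eps$ and $\tau=t-s\ge n^{-2}$,
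\begin{equation}\label{e:mom}
\|\cZ^\eps_{s,t}(x,y)\|_{L^p}\le Ce^{C\tau}(\tau\wedge1)^{-3/2}e^{-K|x-y|/\sqrt{\tau\wedge1}} .
\end{equation}
The limit is the renormalised fundamental solution of $\partial_tu=\Delta u-Yu$ on $\R^3$, in the following sense. Let $\varphi$ be a smooth even probability density supported in the unit ball, and $\varphi_\delta=\delta^{-3}\varphi(\cdot/\delta)$. There are constants $C^\delta$, depending only on $\chi,\varphi,\delta$, such that the fundamental solution $Z^\delta$ of
\[
\partial_tu=\Delta u-(\varphi_\delta*Y_t+C^\delta)u
\]
converges to $Z$ in probability in $C^\eta_{\rm loc}(\mathcal O)$ as $\delta\to0$.
\end{theorem}

\begin{corollary}\label{c:data}
\textup{(a)} Let $\mu_\eps$ be signed measures on $n^{-1}\Z^3$ converging vaguely to $\mu$, with $\sup_\eps\int e^{-K|x|}d|\mu_\eps|<\infty$ for some $K$. Then $\int\cZ^\eps_{0,t}(x,y)\mu_\eps(dx)$ converges in law in $C^\eta_{\rm loc}((0,\infty)\times\R^3)$, $\eta<\frac12$, to $\int Z_{0,t}(x,y)\mu(dx)$. If the lattice densities of $\mu_\eps$ are bounded in $C^{\eta'}$ for some $\eta'>\eta$, the convergence holds on $[0,\infty)\times\R^3$.

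\textup{(b)} For every $\tau>0$,
\[
e^{-c(\eps)\eps^{-4}\tau}P^\eps(\eps^{-4}\tau)\longrightarrow\int Z_{0,\tau}(0,y)\,dy
\]
in law, with convergence of all positive moments. The limit is almost surely positive.
\end{corollary}

Theorem~\ref{t:main} describes times of order $\eps^{-4}$. Our second result shows that $Z$ also governs the survival rate when $t\to\infty$ at fixed $\eps$.

\begin{theorem}\label{t:rate}
There is a finite constant $\lambda$, depending only on $\chi$, such that
\[
\frac1T\log\int_{[0,1]^3}\int_{\R^3}Z_{0,T}(x,y)\,dy\,dx\longrightarrow\lambda
\]
in probability as $T\to\infty$ along the integers. Moreover, almost surely,
\[
\limsup_{t\to\infty}\Big|\frac1t\log P^\eps(t)-c(\eps)-\lambda\eps^4\Big|\le o(\eps^4),
\]
where the right-hand side is deterministic.
\end{theorem}

\begin{remark}
The constants left undetermined in the survival asymptotics of \cite[Sec.~1]{EH24} are thus, in the notation used there, $c=\chi G$, $\bar c=-\chi(1-2\rho)G^2$ and $\alpha_3=-\gamma\chi^2$. We have no closed formulas for $c_\star$ and $\lambda$. Our proof uses the transience of $\Z^3$, so it does not give a new proof of the theorem on the torus.
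\end{remark}

\begin{remark}
Hairer and Labb\'e \cite{HL18} constructed the continuum model on $\R^3$, from a Dirac mass, when the potential is spatial white noise. A scaling limit on $\Z$ in a field of independent walks is proved in \cite{SSSX21}. For the existence of quenched exponents in dynamic environments see \cite{DGRS12,GHM12}, and for annealed exponents of \eqref{e:PAM} at large diffusivity see \cite{GHM09}. Nakashima \cite{Nak19} proved an interchange of limits like Theorem~\ref{t:rate} for directed polymers in dimension $1+1$ with independent weights.
\end{remark}

The proof uses neither regularity structures nor cumulants of high order. Moments of $u^\eps$ are matrix elements of a semigroup of kernels with values in the operators on $L^2(\nu)$. We bound its Taylor coefficients in $\eps$ up to order four by hand. The argument of Lyons' extension theorem \cite{Lyo98} then bounds all the others, even for complex couplings, and the Schwarz lemma turns these bounds into regularity.

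The Gaussian counterpart of this semigroup corresponds to the Hamiltonian with point interactions constructed by Lampart \cite{Lam19}. The linear and logarithmic divergences already appear there, and our subtractions in Section~\ref{s:contr} follow the same pattern. See also the reordered resolvent expansions in \cite{AM23}. For the exclusion process the operators have a hard core, and we have to control its effect uniformly in the degree.

\subsection{Notations}

We write $\jb t=1+|t|$, $*$ for convolution in space and $\star$ for convolution in space and time. The letter $\theta$ denotes a small positive exponent. We fix $\alpha\in(\frac15,\frac14)$ and $K\ge1$. Constants, including those implicit in $\lesssim$, may depend on $\rho,\alpha,K$ and on the order of the moment considered, but not on $n$. Since $K$ is arbitrary, we may always use an earlier estimate with a larger $K$. We use the standard bounds
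\begin{equation}\label{e:heat}
|\nabla^ip_t(x)|\lesssim\jb t^{-(3+i)/2}e^{-K|x|/\sqrt{\jb t}},\qquad i=0,1,2,
\end{equation}
and the norm $|f|_t=\sum_x|f(x)|e^{K|x|/\sqrt{\jb t}}$. This norm decreases with $t$ and is submultiplicative for $*$. Integrals over $n^{-1}\Z^3$ are Riemann sums.

\section{Renormalisation}

\subsection{Joint cumulants and Wick products}

For bounded random variables $(\zeta_i)_{i\in I}$, let $\kappa(J)$ be the joint cumulant of $(\zeta_i)_{i\in J}$. Wick products are defined recursively by
\begin{equation}\label{e:wick}
\prod_{i\in I}\zeta_i=\sum_{A\subset I}\Wick{\zeta_A}\sum_{\pi\text{ partition of }I\setminus A}\ \prod_{J\in\pi}\kappa(J).
\end{equation}
They are multilinear, and have mean zero when $A\ne\emptyset$.

To a functional $F$ of $(\xi_r)_{r\in[0,t]}$ we associate the operator $\Tr[F]$ on $L^2(\nu)$ given by
\[
(f,\Tr[F]f')=\E\big[f(\xi_0)\,F\,f'(\xi_t)\big].
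\]
Thus $\Tr[1]=S_t$ is the exclusion semigroup. Writing $\nu(U)=(1,U1)$ for an operator $U$, we have $\E F=\nu(\Tr[F])$. By the Markov property, $\Tr$ maps a product of functionals of consecutive time intervals to the product of their operators.

\subsection{Values of the constants}

A \emph{mollifier} is an even, finitely supported probability vector $\phi$ on $\Z^3$. The trivial mollifier is $\one_{\{0\}}$. Put $\zeta_t=\phi*\bar\xi_t$, and let $\Cov(z)=\E\,\zeta(0)\zeta(z)$ for space-time points $z$. With $\kappa$ denoting the cumulants of $\zeta$, and $p=0$ at negative times, define
\begin{align*}
\Sigma_2(z)&=p(z)\Cov(z),\\
\Sigma_3(z)&=\int p(z')p(z-z')\kappa(0,z',z)\,dz',\\
\Sigma_4(z)&=q^{(2)}(z)\Cov(z)+\iint p(z')p(z''-z')p(z-z'')\big[\Cov(z'')\Cov(z-z')+\kappa(0,z',z'',z)\big]dz'dz''.
\end{align*}
Here $dz$ is Lebesgue measure times counting measure, $q^{(2)}=p\star\Sigma_2\star p-c_2\,p\star p$, and
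\[
c_2=\int_0^\infty\bar\Sigma_2(t)\,dt,\qquad c_3=\int_0^\infty\bar\Sigma_3(t)\,dt,\qquad c_4=\int_0^{n^2}\bar\Sigma_4(t)\,dt,
\]
with $\bar\Sigma_j(t)=\sum_x\Sigma_j(t,x)$. The integrals converge by \eqref{e:Sigma} below.

\begin{proposition}\label{p:const}
For the trivial mollifier, $c_2=\chi G$ and $c_3=\chi(1-2\rho)G^2$. Moreover, $c_4-\frac12\gamma\chi^2\log n$ converges to a finite limit $c_\star$ as $n\to\infty$.
\end{proposition}

The proof is in Appendix~\ref{s:app}. For $\beta\in\mathbb C$, put $g=\beta n^{-1/2}$ and
\[
Z^{\beta,\phi}_{s,t}(x,y)=\mathbf E\Big[\exp\Big(\int_s^t\Big(g\,\zeta_r(X_r)-\sum_{j=2}^4c_jg^j\Big)dr\Big)\one_{X_t=y}\Bigm|X_s=x\Big].
\]
For the trivial mollifier and $\beta=\beta_\eps:=-\eps\sqrt n$, Proposition~\ref{p:const} gives
\begin{equation}\label{e:link}
\cZ^\eps_{s,t}(x,y)=e^{o(1)(t-s)}\,n^3Z^{\beta,\phi}_{n^2s,n^2t}(nx,ny),
\end{equation}
where $o(1)$ depends only on $\eps$. Note that $|\beta_\eps|\le1$ and $|\beta_\eps|\to1$.

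\section{Operator bounds for the exclusion process}

The functions $\Psi_A=\prod_{x\in A}(\eta_x-\rho)/\sqrt\chi$, for finite $A\subset\Z^3$, form an orthonormal basis of $L^2(\nu)$. We call $|A|$ the degree of $\Psi_A$. Let $a_x\Psi_A=\one_{x\in A}\Psi_{A\setminus\{x\}}$, $a_A=\prod_{x\in A}a_x$ and $a(h)=\sum_xh(x)a_x$. Then $a_x^2=0$, and if $\bar\eta_x$ denotes multiplication by $\eta_x-\rho$,
\begin{equation}\label{e:alg}
\bar\eta_x=\sqrt\chi\,(a_x+a_x^*)+(1-2\rho)a_x^*a_x,\qquad [a_x,a_y^*]=\one_{x=y}(1-2a_x^*a_x).
\end{equation}
Let $\pi_b$ be the exchange across the bond $b$, and $\nabla_b=\pi_b-1$. The generator is $L=\sum_b\nabla_b$, with Dirichlet form $\mathcal D(f)=\frac12\sum_b\|\nabla_bf\|^2$. It preserves the degree and is bounded in each degree. All computations below are first made on vectors of finite degree, and all estimates are uniform in the sites involved.

\subsection{A priori bounds}

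\begin{lemma}\label{l:apriori}
If $|A|=m$, then $\|a_AS_t\|\le C_m\jb t^{-3m/4}$.
\end{lemma}

The first step of the proof is a lattice form of the Hoffmann-Ostenhof inequality \cite{HO77}. Transience is used in a similar way in \cite{SVY00}. The second step is Davies' method of exponential weights.

\begin{proof}
It suffices to bound $a_AS_{2t}$ for $t\ge1$. Put
\[
w(y)=\sum_{x\in A}\frac{t}{t+|y-x|^2},\qquad W=\sum_yw(y)a_y^*a_y .
\]
For $b=\{x,y\}$ we have $\|a_yf\|=\|a_x\pi_bf\|$, so $\big|\|a_xf\|-\|a_yf\|\big|\le\|\nabla_bf\|$. Hardy's inequality on $\Z^3$ states that $\sum_yh(y)^2/(1+|y|^2)\lesssim\sum_{x\sim y}|h(x)-h(y)|^2$ for $h\in\ell^2$. Applied to translates of $h(y)=\|a_yf\|$, it gives
\begin{equation}\label{e:hardy}
t^{-1}(f,Wf)\le C_m\mathcal D(f).
\end{equation}

The operator $W$ is diagonal, with eigenvalues $W(B)=\sum_{y\in B}w(y)$. For real $f=\sum_Bf(B)\Psi_B$ and $0\le r\le1$, symmetrisation yields
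\begin{align*}
(f,e^{rW}Le^{-rW}f)+\mathcal D(f)&=\sum_{b,B}\big[\cosh\big(rW(B)-rW(\pi_bB)\big)-1\big]f(B)f(\pi_bB)\\
&\le C_mr^2t^{-1}(f,Wf),
\end{align*}
because $|w(x)-w(y)|^2\le C_mw(x)/t$ for $x\sim y$. By \eqref{e:hardy}, the norm $\|e^{csW/t}S_sf\|$ is therefore non-increasing in $s\in[0,t]$ if $c=c(m)>0$ is small. Hence $\|e^{cW}S_t\|\le1$.

Let $\varsigma$ be the stirring permutation at time $t$, which has the same law as its inverse. The operator $S_t$ is the mean of the unitary induced by $\varsigma$, so Jensen's inequality gives
\[
\|a_AS_tf'\|^2\le\sum_{|B|=m}\PP(\varsigma A=B)\|a_Bf'\|^2 .
\]
Liggett's inequality \cite[Prop.~VIII.1.7]{Lig85} gives $\PP(B\subset\varsigma A)\le\prod_{y\in B}\PP(y\in\varsigma A)$, and $\PP(y\in\varsigma A)\lesssim t^{-3/2}w(y)$ by \eqref{e:heat}. The sum is thus at most $C_mt^{-3m/2}(f',W^mf')$. Take $f'=S_tf$.
\end{proof}

\subsection{Contractions}\label{s:contr}

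Write $p_s^y=p_s(\cdot-y)$, and
\[
E_s=a_xS_sa_y^*,\qquad \mathring E_s=E_s-p_s(x-y)S_s .
\]
Then $E_s1=p_s(x-y)$, and Lemma~\ref{l:apriori} gives $\|E_s\|\lesssim\jb s^{-3/2}$.

\begin{lemma}\label{l:comm}
For all $u,s,v\ge0$,
\begin{align}
\|S_sa_y^*S_v-a^*(p_s^y)S_{s+v}\|&\lesssim\jb s^{-1}\jb v^{-7/12},\label{e:comm}\\
\|S_u\mathring E_sS_v\|&\lesssim\jb s^{-11/12}\jb{u+s+v}^{-7/12},\label{e:contr}\\
\|S_s\bar\eta_xS_s\|\lesssim\jb s^{-3/4},\qquad\|S_s(\bar\eta_x-\bar\eta_y)S_s\|&\lesssim|x-y|\jb s^{-5/4}+\jb s^{-1}.\label{e:cont}
\end{align}
\end{lemma}

\begin{proof}
For $h=\sum h(A)\Psi_A$ of finite degree with $\|h\|_1=\sum|h(A)|<\infty$, put $h^\dagger=\sum h(A)a_A^*$. Since $\pi_bh^\dagger=(\pi_bh)^\dagger\pi_b$, we have $Lh^\dagger-h^\dagger L-(Lh)^\dagger=\sum_b(\nabla_bh)^\dagger\nabla_b$. By Duhamel's formula,
\begin{equation}\label{e:duh}
S_sh^\dagger-(S_sh)^\dagger S_s=\int_0^s\sum_bS_{s-r}(\nabla_bS_rh)^\dagger\,\nabla_bS_r\,dr .
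\end{equation}
For $b=\{x,x'\}$ we have $\|\nabla_bf\|\le2\|a_xf\|+2\|a_{x'}f\|$. So for $\|f\|=1$, Lemma~\ref{l:apriori} and the spectral theorem give
\begin{equation}\label{e:grad}
\sup_b\|\nabla_bS_tf\|\lesssim\jb t^{-3/4},\qquad\sum_b\|\nabla_bS_tf\|^2\lesssim t^{-1}.
\end{equation}
The $\ell^3$ norm of $b\mapsto\|\nabla_bS_tf\|$ is then $O(t^{-7/12})$.

Take $h=\Psi_{\{y\}}$. Then $(\nabla_bS_rh)^\dagger\nabla_b=(p_r^y(x')-p_r^y(x))(a_x^*-a_{x'}^*)\nabla_b$. The range of $\nabla_b$ involves only sets containing exactly one of $x,x'$. The range of this operator therefore involves only sets containing both, and Lemma~\ref{l:apriori} with $m=2$ gains a factor $\jb{s-r}^{-3/2}$ from $S_{s-r}$. We apply H\"older's inequality in $b$, with $\|\nabla p_r\|_{3/2}\lesssim\jb r^{-1}$. When $r+v\le1$ we use $\|\nabla p_r\|_1\lesssim1$ instead. The left side of \eqref{e:comm} is then bounded by a multiple of
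\[
\int_0^s\jb{s-r}^{-3/2}\jb r^{-1}\jb{r+v}^{-7/12}dr\lesssim\jb s^{-1}\jb v^{-7/12}.
\]

Next, \eqref{e:alg} gives, for real $h$,
\begin{gather}
\|a^*(h)f\|\le\|h\|_2\|f\|+\|a(h)f\|,\label{e:astar}\\
a_xa^*(p_s^y)=p_s(x-y)(1-2a_x^*a_x)+a^*(p_s^y)a_x .\label{e:swap}
\end{gather}
If $s$ is the largest of $u,s,v$, then \eqref{e:contr} follows from $\|\mathring E_s\|\lesssim\jb s^{-3/2}$. Otherwise we may assume, taking adjoints, that $v$ is the largest. By \eqref{e:comm}, \eqref{e:swap}, \eqref{e:astar} and Lemma~\ref{l:apriori},
\[
\|\mathring E_sS_v\|\lesssim\jb s^{-1}\jb v^{-7/12}+\jb s^{-3/4}\jb v^{-3/4}+\jb v^{-3/2},
\]
which proves \eqref{e:contr}. The first bound in \eqref{e:cont} is immediate. For the second, the terms $a^*a$ contribute $O(\jb s^{-3/2})$. For the other terms use \eqref{e:comm} with $v=0$, and \eqref{e:astar} with $h=p_s^x-p_s^y$.
\end{proof}

The logarithmic divergence comes from the operator
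\[
Q=a_{x_1}S_u\mathring E_sS_va_{x_4}^*,
\]
where $\mathring E_s$ is taken at the sites $(x_2,x_3)$. Put $t=u+s+v$, $\Pi=\jb u\jb s\jb v$ and $\varpi=p_{u+s}(x_1-x_3)p_{s+v}(x_2-x_4)$.

\begin{lemma}\label{l:Q}
There is $\theta>0$ such that, for all $r\ge0$,
\[
\|Q\|\lesssim\Pi^{-1},\qquad|\nu(Q)-\varpi|\lesssim\Pi^{-1-\theta},\qquad\|(Q-\nu(Q)S_t)S_r\|\lesssim\Pi^{-1+\theta}\jb r^{-3\theta}.
\]
\end{lemma}

\begin{proof}
Let $m=\min(\jb u,\jb s,\jb v)$ and $\mu=m/\jb t$, so that $m^3\le\Pi\le m^3\mu^{-2}$. We interpolate between three estimates. First, by Lemma~\ref{l:apriori}, \eqref{e:contr} and \eqref{e:heat},
\begin{equation}\label{e:Q1}
\|Q\|+\varpi\lesssim\jb u^{-3/4}\jb s^{-11/12}\jb v^{-3/4}\jb t^{-7/12}\le\Pi^{-1}\mu^{1/12}.
\end{equation}

Second, apply \eqref{e:comm} to the factor $S_sa_{x_3}^*S_{v/2}$ in $Q$. The remaining factors $a_{x_1}S_ua_{x_2}$ and $S_{v/2}a_{x_4}^*$ are each $O(m^{-3/4})$, so the error is $O(m^{-37/12})$. Now use \eqref{e:swap}. Its scalar term cancels the subtraction in $\mathring E_s$, and its term $a_{x_2}^*a_{x_2}$ contributes $O(m^{-9/2})$. Thus
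\[
Q=\big[a_{x_1}S_ua^*(p_s^{x_3})\big]\big[a_{x_2}S_{s+v}a_{x_4}^*\big]+O(m^{-37/12}).
\]
Multiply by $S_r$ and apply \eqref{e:contr}, first to the right bracket and then to the left one. This gives
\begin{equation}\label{e:Q2}
\|(Q-\varpi S_t)S_r\|\lesssim m^{-3}\big(m^{-1/12}+(m/\jb r)^{7/12}\big).
\end{equation}
Applying $\nu$ and letting $r\to\infty$ gives $|\nu(Q)-\varpi|\lesssim m^{-37/12}$. Together with \eqref{e:Q1},
\[
\Pi\,|\nu(Q)-\varpi|\lesssim\min\big(\mu^{1/12},\mu^{-3}\jb t^{-1/12}\big)\le\jb t^{-3\theta}\le\Pi^{-\theta}.
\]

Third, let $h$ have degree at most two and $\|h\|_1\le1$. Then
\begin{gather*}
a_x^*h^\dagger=(a_x^*h)^\dagger,\qquad\|(a_xh^\dagger-(a_xh)^\dagger)S_r\|\lesssim\jb r^{-3/4},\\
\|S_sh^\dagger S_r-(S_sh)^\dagger S_{s+r}\|\lesssim s\jb r^{-3/4}.
\end{gather*}
The second relation holds because $a_xa_A^*$ equals $a^*_{A\setminus\{x\}}(1-a_x^*a_x)$ if $x\in A$, and $a_A^*a_x$ otherwise. The third follows from \eqref{e:duh} and \eqref{e:grad}. Start with $h=1$ and apply these relations to the factors of $Q$ from right to left. As $Q1=\nu(Q)$, we obtain
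\begin{equation}\label{e:Q3}
\|(Q-\nu(Q)S_t)S_r\|\lesssim\jb t\jb r^{-3/4}.
\end{equation}

The last claim follows from \eqref{e:Q1} if $m\ge\jb r$. Otherwise use \eqref{e:Q3} when $m\le\jb r^{1/8}$, and \eqref{e:Q2} when $m>\jb r^{1/8}$. With \eqref{e:Q1}, this gives
\[
\Pi\,\|(Q-\nu(Q)S_t)S_r\|\lesssim\min\big(\mu^{1/12},\mu^{-3}(m/\jb r)^{1/96}\big)\le(m/\jb r)^{3\theta}.\qedhere
\]
\end{proof}

\subsection{Cumulants and Wick products of order at most four}

Fix $0=t_0<t_1<\dots<t_j<t_{j+1}=t$, with gaps $s_i=t_{i+1}-t_i$. Put $I=\{1,\dots,j\}$ and $\zeta_i=\bar\xi_{t_i}(x_i)$. Then
\begin{equation}\label{e:word}
\Tr\Big[\prod_{i\in I}\zeta_i\Big]=S_{s_0}\bar\eta_{x_1}S_{s_1}\cdots\bar\eta_{x_j}S_{s_j}.
\end{equation}
By \eqref{e:alg}, this is a combination of \emph{words} in the three \emph{letters} $a$, $a^*$ and $a^*a$. For $j\le4$, the only words with non-zero mean are
\[
(a,a^*),\quad(a,a^*a,a^*),\quad(a,a^*a,a^*a,a^*),\quad(a,a^*,a,a^*),\quad(a,a,a^*,a^*).
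\]
It follows that, for $2\le j\le4$,
\begin{equation}\label{e:kappa}
\kappa(I)=\chi(1-2\rho)^{j-2}\prod_{i=1}^{j-1}p_{s_i}(x_{i+1}-x_i)+\one_{j=4}\,\chi^2(\nu(Q)-\varpi).
\end{equation}
We record two consequences.
\begin{itemize}
\item[(K1)] Let $|J|\in\{2,3\}$, and let $t'$ lie between the first and last of the times $(t_i)_{i\in J}$. Then $|\kappa(J)|\lesssim\prod s^{-3/4}$, where $s$ runs over the $|J|$ gaps of the set $\{t_i\}_{i\in J}\cup\{t'\}$.
\item[(K2)] For $j=4$ we have $|\kappa(I)|\lesssim(\jb{s_1}\jb{s_2}\jb{s_3})^{-1-\theta}$. At fixed times, $\kappa(I)\to0$ as the diameter of $\{x_i\}$ tends to infinity.
\end{itemize}
For the last assertion, split the sites into two distant groups. With probability tending to one, the corresponding variables are determined by the initial states and clocks in two disjoint regions.

Call an operator depending on these times and sites \emph{admissible} if its norm is bounded by a function of $(t_1,\dots,t_j,t)$ alone that is homogeneous of degree $-3j/4$ and integrable in $(t_1,\dots,t_j)$. The integral is then a constant times $t^{j/4}$. An example of such a function is $\prod s_i^{-e_i}$ with $0\le e_i<1$ and $\sum e_i=3j/4$.

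\begin{proposition}\label{p:wick}
For $1\le j\le4$, the operator $\Tr[\Wick{\zeta_I}]$ is admissible.
\end{proposition}

\begin{proof}
Call a gap of a word \emph{critical} if the letter to its left ends with $a$ and the letter to its right begins with $a^*$. A \emph{cluster} is a maximal run of letters joined by critical gaps. It is \emph{complete} if it begins with $a$ and ends with $a^*$. A complete cluster $U$ with $l$ letters is of the form $(a,a^*a,\dots,a^*a,a^*)$, so it is a product of $l-1$ operators $E$. Let $\mathcal N$ be obtained from \eqref{e:word} by replacing each complete cluster by $U-\nu(U)S_s$, where $s$ is its duration.

We bound each word of $\mathcal N$ by assigning exponents $e_i$ to the gaps. By Lemma~\ref{l:apriori}, an incomplete cluster with $l$ letters provides the exponent $\frac34$ on each of its $l-1$ inner gaps. It also provides $\frac34$ on the gap to its left if it begins with $a^*$, or else on the gap to its right. No gap is claimed by two such clusters, since it would then be critical.

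For a complete cluster, replace the factors $E$ one at a time by $\nu(E)S$, starting from one end, and use \eqref{e:contr}. Each resulting term has exponent $\frac34$ on $l-2$ inner gaps and $\frac{11}{12}$ on the remaining inner gap. It also has $\frac7{12}$ on the adjacent gap at the chosen end. For both kinds of cluster the exponents add up to $3l/4$.

A word is therefore admissible if each complete cluster has its own unclaimed adjacent gap. A cluster at either end of the word can use $s_0$ or $s_j$. Since $j\le4$, the only exceptions are the words $(\ell,a,a^*,\ell')$ with $\ell\in\{a,a^*a\}$ and $\ell'\in\{a^*,a^*a\}$. These contain $Q$. If $\ell$ or $\ell'$ is $a^*a$, then $\|Q\|\lesssim\Pi^{-3/4}$ and Lemma~\ref{l:apriori} on an outer gap give admissibility. The remaining word is $S_{s_0}QS_{s_4}$. By Lemma~\ref{l:Q} it is admissible up to a scalar multiple of $S_t$. The same then holds for $\mathcal N$.

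A subword $(a,a^*a,\dots,a^*a,a^*)$ is a complete cluster whatever the other letters are. By \eqref{e:kappa}, therefore, modulo scalar multiples of $S_t$,
\[
\mathcal N\equiv\Tr\Big[\prod_{i\in I}\zeta_i\Big]-\sum_{J\text{ interval}}\kappa(J)\Tr\Big[\prod_{i\in I\setminus J}\zeta_i\Big]\equiv\Tr[\Wick{\zeta_I}]+\sum_{J\text{ not an interval}}\kappa(J)\Tr[\Wick{\zeta_{I\setminus J}}].
\]
Here $2\le|J|<j$, and the second step is \eqref{e:wick}. The last sum is admissible by (K1) and induction on $j$. Hence $\Tr[\Wick{\zeta_I}]+cS_t$ is admissible for some scalar $c$. Applying $\nu$ shows that $|c|$ obeys the same bound.
\end{proof}

By multilinearity, Proposition~\ref{p:wick} and the bounds in (K1) and (K2) remain true when each $\zeta_i$ carries its own mollifier.

\section{Bounds on renormalised kernels}

In this section all mollifiers are supported in $\{|x|\le\delta n\}$, where $1/n\le\delta\le1$, and all bounds are uniform in them. A superscript $0$ means that the mollifiers are trivial. We write $o(1)$ for a quantity that tends to zero when first $n\to\infty$ and then $\delta\to0$.

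\subsection{The mean}

Let $q^{(j)}_t(x)$ be the coefficient of $g^j$ in $\E Z^{\beta,\phi}_{0,t}(0,x)$. Put $r_j=\Sigma_j\star p-c_jp$. Expanding the exponential, and then moments into cumulants, gives
\begin{equation}\label{e:q}
q^{(0)}=p,\quad q^{(1)}=0,\quad q^{(2)}=p\star r_2,\quad q^{(3)}=p\star r_3,\quad q^{(4)}=p\star r_4+q^{(2)}\star r_2 .
\end{equation}

\begin{lemma}\label{l:mean}
For $2\le j\le4$ and $0<t\le n^2$,
\[
|q_t^{(j)}|_t\lesssim\jb t^{j/4}\Big(1+\one_{j=4}\log\frac{2n^2}{\jb t}\Big),\qquad|q_t^{(j)}-q_t^{(j),0}|_t\lesssim\delta^{\theta}n^{j/2}.
\]
\end{lemma}

\begin{proof}
We shall show that
\begin{equation}\label{e:Sigma}
|\Sigma_j(s)|_s\lesssim\jb s^{j/4-2}.
\end{equation}
Suppose this holds for a given $j$. Then, for $s\le t$,
\begin{equation}\label{e:taylor}
|\Sigma_j(s)*p_{t-s}-\bar\Sigma_j(s)p_t|_t\lesssim\jb s^{j/4-1}\jb t^{-1}.
\end{equation}
This is trivial for $s\ge t/2$. For $s\le t/2$, use that $\Sigma_j(s)$ is even in space, and that \eqref{e:heat} bounds the norm of $\frac12(p^y_{t-s}+p^{-y}_{t-s})-p_t$ by $C\jb t^{-1}(s+|y|^2)e^{K|y|/\sqrt{\jb t}}$. Now
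\[
r_j(t)=\int_0^t\big[\Sigma_j(s)*p_{t-s}-\bar\Sigma_j(s)p_t\big]ds-\Big(c_j-\int_0^t\bar\Sigma_j(s)\,ds\Big)p_t .
\]
Hence $|r_j(t)|_t\lesssim\jb t^{j/4-1}$, with the additional logarithm if $j=4$. The first claim follows by \eqref{e:q}.

For $j=2,3$, \eqref{e:kappa} gives $|\Sigma_j(s)|_s\lesssim\jb s^{-3/2}$. This implies \eqref{e:Sigma}, and so $|q^{(2)}_t|_t\lesssim\jb t^{1/2}$ for all $t$. Then, by (K2),
\[
|\Sigma_4(t)|_t\lesssim\jb t^{-1}+\int_{u+s+v=t}\big(\jb{u+s}^{-3/2}\jb{s+v}^{-3/2}+\Pi^{-1-\theta}\big)du\,dv\lesssim\jb t^{-1},
\]
where the fourth cumulant contributes only $O(\jb t^{-1-\theta})$.

For the differences, note that $|\Cov-\Cov^0|(s,x)\lesssim\jb s^{-3/2}(\delta^2n^2/\jb s)^\theta$. The third and fourth cumulants contribute to \eqref{e:Sigma} with an extra factor $\jb s^{-\theta}\le(\delta^2n^2/\jb s)^\theta$. The same computation thus bounds the differences of $\Sigma_j$, $r_j$ and $q^{(j)}$ with the extra factor $(\delta^2n^2/\jb t)^\theta$, and without the logarithm.
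\end{proof}

\subsection{The first four orders}

Fix $k\ge1$, mollifiers $\phi_1,\dots,\phi_k$ and complex numbers $\omega_l$ with $|\omega_l|\le1$. For $\bx,\by\in(\Z^3)^k$ put
\[
\cT_t(\bx,\by)=\Tr\Big[\prod_{l=1}^kZ^{\omega_l\beta,\phi_l}_{0,t}(x_l,y_l)\Big]=\sum_{j\ge0}g^j\,\cT_t^{(j)}(\bx,\by).
\]
These operator-valued kernels form a semigroup, and so do $\mathcal P_t=\cT_t^{(0)}=p_t^{\otimes k}S_t$. With $|\bx-\by|=\sum_l|x_l-y_l|$, let $\|A\|_{(t)}$ be the supremum of all row sums and column sums of the matrix
\[
\|A(\bx,\by)\|\,e^{K|\bx-\by|/\sqrt{\jb t}}.
\]
This norm is submultiplicative and decreases with $t$. Moreover $\|\mathcal P_s\|_{(t)}\lesssim1$ for $s\le t$. Define
\[
B_j=\sup_{0<t\le n^2}n^{-j/2}(t/n^2)^{-j\alpha}\|\cT_t^{(j)}\|_{(t)},
\]
and define $D_j$ in the same way from $\cT_t^{(j)}-\cT_t^{(j),0}$.

\begin{proposition}\label{p:four}
For $1\le j\le4$, we have $B_j\lesssim1$ and $D_j=o(1)$.
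\end{proposition}

\begin{proof}
For $t\le1$ we have $\|\cT_t^{(j)}\|_{(t)}\lesssim t\log n$, which suffices for both claims. Since $\alpha<\frac14$, it remains to prove, uniformly in $1\le t\le n^2$, that
\begin{equation}\label{e:goal}
\|\cT_t^{(j)}\|_{(t)}\lesssim t^{j/4}\big(1+\log(n^2/t)\big),\qquad\|\cT_t^{(j)}-\cT_t^{(j),0}\|_{(t)}=o(1)\,n^{j/2}.
\end{equation}
By reversibility it is enough to consider row sums.

\emph{Step 1: reduction to skeletons.} Expand the $k$ exponentials and apply \eqref{e:wick}. A resulting diagram has $k$ lines, which carry time-ordered vertices joined by edges $p$. Each vertex is a counterterm or a noise. The noises are divided into a Wick-ordered set $A$ and cumulant blocks of size at least two.

An \emph{insertion} is a non-empty run of consecutive vertices of one line that consists of counterterms and entire blocks. Maximal insertions are disjoint, and deleting them leaves a diagram without insertions, which we call a \emph{skeleton}. Conversely, every diagram arises exactly once by putting at most one insertion into each edge of a skeleton. The insertions of order $i$ in an edge sum to $q^{(i)}$. Thus $\cT^{(j)}_t$ is a finite sum of skeletons with $j'$ vertices and edges $q^{(i)}$, whose orders $i$ add up to $j-j'$.

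For $j'=0$, Lemma~\ref{l:mean} gives \eqref{e:goal}. For $j'\ge1$, at most one edge differs from $p$, since $q^{(1)}=0$, and its order is at most three. Fix the times and the starting points $\bx$. Replace each edge by its absolute value times its exponential weight, and divide by $t^{(j-j')/4}$. This defines a measure $\mu$ of bounded mass on the positions of the vertices and endpoints. It is a product over the lines.

\emph{Step 2: skeletons without a block of size four.} We claim that
\begin{equation}\label{e:skel}
\int\|\Tr[\Wick{\zeta_A}]\|\prod_J|\kappa(J)|\,d\mu
\end{equation}
is bounded by an integrable function of the times that is homogeneous of degree $-3j'/4$. The first factor is covered by Proposition~\ref{p:wick}.

A block lying on one line surrounds another vertex of that line, since it is not an insertion. So (K1) applies to it. There is at most one such block, since two of them would together form an insertion. We integrate its times first.

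Consider a pair $\{a,b\}$ on different lines. One of these lines has only edges $p$. By \eqref{e:heat}, the $\mu$-density of the position of its vertex is $O(\jb{t_a\wedge t_b}^{-3/2})$. As $\sum_xp_s(x)^2\lesssim\jb s^{-3/2}$,
\[
\|\kappa(\{a,b\})\|_{L^2(\mu)}\lesssim(t_a\wedge t_b)^{-3/4}|t_a-t_b|^{-3/4}.
\]
By \eqref{e:kappa}, the cumulant of a triple not lying on one line is bounded by the covariance of such a pair times $Cs^{-3/4}$, where $s$ is its other gap. There are at most two blocks, so the claim follows from the Cauchy--Schwarz inequality. Integrating over the times gives the first bound in \eqref{e:goal}.

For the second bound, a change of the mollifier in an edge $q^{(i)}$ is controlled in the same way by Lemma~\ref{l:mean}. It remains to change the mollifiers at the vertices. Fix $\upsilon>0$. By the claim, the times with some gap smaller than $\upsilon n^2$ contribute at most $n^{j/2}$ times a quantity that vanishes with $\upsilon$. For the other times, \eqref{e:cont} shows that $\Tr[\prod_{i\in J}\zeta_i]$ is $O_\upsilon(n^{-3|J|/2})$ for every set $J$ of vertices. It also shows that this operator changes by $o(1)n^{-3|J|/2}$ when the mollifiers are removed. Cumulants and Wick products are polynomials in these operators and their means. These times therefore contribute $o(1)n^{j/2}$, and we let $\upsilon\to0$.

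\emph{Step 3: a block of size four.} This block meets at least two lines. Let $t_1$ be its first time, and fix its three gaps. Two vertices on different lines, after arbitrary shifts, are within distance $R$ on a set of $\mu$-measure $O(R^3\jb{t_1}^{-3/2})$. By (K2), $\int|\kappa|\,d\mu\to0$ as $t_1\to\infty$, uniformly in $\bx$, $t$ and the mollifiers. Also by (K2), it is dominated by an integrable function of the three gaps. This skeleton is thus $O(t)$, and $o(t)$ as $t\to\infty$. This suffices for both bounds in \eqref{e:goal}.
\end{proof}

\subsection{Higher orders and pointwise bounds}

We state the result in macroscopic variables. For real $|\beta|\le2$ and $x,y\in n^{-1}\Z^3$, write
\[
Z^{n,\phi}_{s,t}(x,y)=n^3Z^{\beta,\phi}_{n^2s,n^2t}(nx,ny),\qquad p^n_\tau(x)=n^3p_{n^2\tau}(nx),\qquad R_{s,t}=Z^{n,\phi}_{s,t}-p^n_{t-s}.
\]
We omit $\phi$ when it is trivial. Put $\ell_\tau=\sqrt{\tau\wedge1}+1/n$ and $\fg_\tau(x)=\ell_\tau^{-3}e^{-K|x|/\ell_\tau}$. Then $\fg_\tau*\fg_{\tau'}\lesssim\fg_{\tau+\tau'}$, with a larger $K$ on the left.

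\begin{proposition}\label{p:bounds}
\textup{(a)} For every $k$ and all $\tau\ge0$,
\[
\Big\|\Tr\Big[\prod_{l=1}^kZ^{n,\phi_l}_{0,\tau}(x_l,y_l)\Big]\Big\|\le Ce^{C\tau}\prod_{l=1}^k\fg_\tau(x_l-y_l).
\]
\textup{(b)} Let $\tau$ range over a bounded set, $|y-y'|\le h\le\sqrt\tau$ and $0\le\tau'-\tau\le h^2$. For every $p$,
\[
\|R_{0,\tau}(x,y)\|_{L^p}\lesssim\tau^\alpha\fg_\tau(x-y),\qquad\|R_{0,\tau}(x,y)-R_{0,\tau'}(x,y')\|_{L^p}\lesssim h^{2\alpha}\fg_\tau(x-y).
\]
The analogous bound holds when the initial point is moved.

\noindent\textup{(c)} For fixed $\tau>0$, $\sup_{x,y}\E|Z^{n,\phi}_{0,\tau}(x,y)-Z^n_{0,\tau}(x,y)|^2=o(1)$.
\end{proposition}

\begin{proof}
We begin in microscopic variables, with complex $\beta$. The semigroup property reads
\[
\cT^{(j)}_{2s}=\mathcal P_s\cT_s^{(j)}+\cT_s^{(j)}\mathcal P_s+\mathcal E_s,\qquad\mathcal E_s=\sum_{0<i<j}\cT_s^{(i)}\cT_s^{(j-i)}.
\]
Let $j\ge5$. The potential has degree four in $g$, so $\cT_s^{(j)}=O(s^2)$ as $s\to0$ at fixed $n$. Iteration therefore gives, with $t_l=2^{-l}t$,
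\[
\cT_t^{(j)}=\sum_{l\ge1}\ \sum_{0\le i<2^{l-1}}\mathcal P_{2it_l}\,\mathcal E_{t_l}\,\mathcal P_{t-(2i+2)t_l}.
\]
Since $\sum_l2^{l(1-5\alpha)}<\infty$, we obtain, with $C$ independent of $j$,
\[
B_j\le C\sum_{0<i<j}B_iB_{j-i},\qquad D_j\le C\sum_{0<i<j}D_i\,(B_{j-i}+B^0_{j-i}).
\]
By Proposition~\ref{p:four} and comparison with the Catalan numbers, $B_j\le C^j$. By induction, $D_j=o(1)$ for each $j$. So there is $c_0>0$ such that
\begin{equation}\label{e:small}
\|\cT_t-\mathcal P_t\|_{(t)}\le C|\beta|(t/n^2)^\alpha,\qquad\|\cT_t-\cT_t^0\|_{(t)}=o(1),
\end{equation}
whenever $t\le n^2$ and $|\beta|(t/n^2)^\alpha\le c_0$.

Let $M(t)=\jb t^{3k/2}\sup_{\bx,\by}\|\cT_t(\bx,\by)\|e^{K|\bx-\by|/\sqrt{\jb t}}$. The identity $\cT_{2t}=(\cT_t-\mathcal P_t)\cT_t+\mathcal P_t\cT_t$ gives $M(2t)\le\frac12M(t)+C$ in this range, provided that $c_0$ is small. Since $M(t)\lesssim1$ for $t\le1$, we get $M(t)\lesssim1$ throughout the range.

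This proves (a) for small $\tau$. For larger $\tau$, write $\cT_t$ as a product of $O(1+\tau)$ equal factors of fixed small macroscopic duration. Bound one factor by $M$ and the others by \eqref{e:small}. The same product, with at least two factors and telescoped, shows that $\sup_{\bx,\by}\|(\cT_t-\cT^0_t)(\bx,\by)\|=o(1)n^{-3k}$ for $t=n^2\tau$. Taking $k=2$ and expanding the square proves (c).

Next, take $k$ even and half of the couplings equal to $\beta$, the other half to $\bar\beta$. The bound on $M$ shows that the entire $L^k$-valued function $\beta\mapsto R_{0,\tau}(x,y)$ is bounded by $C\fg_\tau(x-y)$ on the disc $|\beta|\le c_0\tau^{-\alpha}$. It vanishes at $0$. The Schwarz lemma gives the first bound of (b) for small $\tau$. For other $\tau$ it follows from (a).

For the second bound, put $u_l=(1-2^{-l})\tau$ and choose $l_0$ with $h^2\le2^{-l_0}\tau<2h^2$. For $\tilde\tau\in\{\tau,\tau'\}$, we have the identity of kernels
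\[
R_{0,\tilde\tau}=\sum_{l<l_0}Z^{n,\phi}_{0,u_l}\,R_{u_l,u_{l+1}}\,p^n_{\tilde\tau-u_{l+1}}+Z^{n,\phi}_{0,u_{l_0}}R_{u_{l_0},\tilde\tau}.
\]
By H\"older's inequality the last term is $O(h^{2\alpha}\fg_\tau)$ in $L^p$. In the $l$-th term only the heat kernel depends on the endpoint. By \eqref{e:heat}, its increment is $O(h(2^{-l}\tau)^{\alpha-1/2}\fg_\tau)$, and these sum to $O(h^{2\alpha}\fg_\tau)$. The initial point is handled by time reversal.
\end{proof}

\section{Identification of the limit}\label{s:ident}

From now on $\beta=\beta_\eps$. Let $Z^{n,\delta}$ denote $Z^{n,\phi}$ for the mollifier $\phi$ proportional to $\varphi(\cdot/\delta n)$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{e:link} we may replace $\cZ^\eps$ by $Z^n$. Proposition~\ref{p:bounds}(a) gives \eqref{e:mom}. By part (b) and Kolmogorov's criterion, the local $C^\eta$ norms of $Z^n$ and $Z^{n,\delta}$ have uniformly bounded moments for $\eta<2\alpha$. Since $\alpha<\frac14$ is arbitrary, both families are tight in $C^\eta_{\rm loc}(\mathcal O)$ for all $\eta<\frac12$.

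Fix $\delta$. We first check that the counterterm $n^2\sum_jc_jg^j$ has a limit $C^\delta$. The function $n^3\Cov(n^2t,nx)$ is bounded by $C(\delta)\jb t^{-3/2}$ and converges locally uniformly to the covariance of $\varphi_\delta*Y$. By Donsker's theorem and dominated convergence, $nc_2$ converges. So does the part of $c_4$ that does not involve the fourth cumulant. The limits depend only on $\chi,\varphi,\delta$. The remaining part of $c_4$ tends to zero by (K2) and dominated convergence, because $\sup\phi\to0$. Finally, \eqref{e:kappa} gives $|c_3|\lesssim(\int_0^\infty\|\phi*p_s\|_\infty ds)^2=O_\delta(n^{-2})$.

Up to a factor tending to one, $n^{3/2}\zeta_{n^2t}(nx)$ is the fluctuation field tested against $\varphi_\delta(\cdot-x)$. By \cite{Rav92} it converges in law, locally uniformly, to $\varphi_\delta*Y_t(x)$. The sign of $\eps$ is irrelevant, as $Y$ is symmetric in law. Test $Z^{n,\delta}_{s,t}$ against compactly supported continuous functions of $x$ and $y$, and use the Feynman--Kac formula. The Feynman--Kac weight is bounded in $L^2$ of the joint law of $\xi$ and $X$, by Proposition~\ref{p:bounds}(a) with coupling $2\beta_\eps$. We may therefore truncate it and apply Donsker's theorem. With tightness, this shows that $Z^{n,\delta}\to Z^\delta$ in law, jointly for finitely many choices of $\delta$ and $\varphi$.

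By Proposition~\ref{p:bounds}(c) and Fatou's lemma, $Z^\delta_{s,t}(x,y)$ is Cauchy in $L^2$ as $\delta\to0$, with a limit $Z$ that does not depend on $\varphi$. The H\"older bounds pass to $Z^\delta$, so this convergence holds in probability in $C^\eta_{\rm loc}(\mathcal O)$. A second application of (c) shows that the finite-dimensional distributions of $Z^n$ converge to those of $Z$. Moments converge by \eqref{e:mom}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:data}]
Insert a continuous cut-off in $x$ for (a), and in $y$ for (b). The truncated quantities converge by Theorem~\ref{t:main}. By Proposition~\ref{p:bounds}, with $K$ large, the remainders and their H\"older norms are uniformly small in every $L^p$. If the initial densities are bounded, part (b) of that proposition shows that $\int R_{0,t}(x,y)\mu_\eps(dx)$ has increments $O(h^{2\alpha})$ in $L^p$ up to $t=0$. The free evolution preserves H\"older bounds, which gives tightness up to $t=0$. Positivity follows from Lemma~\ref{l:lower} below.
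\end{proof}

\section{Proof of Theorem~\ref{t:rate}}

We work in macroscopic variables, with $T$ an integer. Let $U^n(t)=\int Z^n_{0,t}(0,y)\,dy$. By \eqref{e:link}, we must show that the limit points of $t^{-1}\log U^n(t)$ are close to $\lambda$ for small $\eps$. At fixed $n$ the potential is bounded, so $t$ may be restricted to an arithmetic progression. For $z\in\Z^3$, let $\square_z=z+[0,1)^3$ and
\[
F_T(z)=\int_{\square_0}\int_{\square_z}Z_{0,T}(x,y)\,dy\,dx .
\]
Define $F^n_T$, $F_T^{n,\delta}$ and $F_T^\delta$ likewise. By Proposition~\ref{p:bounds}(a), all four have $L^p$ norm at most $e^{C_pT-|z|}$.

\subsection{Lower tails and concentration}

\begin{lemma}\label{l:lower}
For fixed $t,R>0$, the negative part of $\log\inf_{|x|,|y|\le R}Z^{n,\phi}_{0,t}(x,y)$ is bounded in every $L^p$, uniformly in $\phi$ and large $n$. Moreover, $\|\log F_T(z)\|_{L^p}\le C_{p,R}T$ for $|z|\le RT$, and likewise for $F^n_T$, $F^{n,\delta}_T$ and $F^\delta_T$.
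\end{lemma}

\begin{proof}
Take an integer $m$ with $m_0(t,R)\le m\le tn^2$, and put $\tau=t/m$. By Proposition~\ref{p:bounds}(b) and Kolmogorov's criterion, the supremum of $|R_{i\tau,(i+1)\tau}|$ over a pair of cubes of side $\sqrt\tau$ is $O(\tau^{\alpha-3/2})$ in every $L^p$. On the other hand, $p^n_\tau(x)\gtrsim\tau^{-3/2}$ for $|x|\le10\sqrt\tau$. By a union bound, outside an event of probability $C_pm^{-p}$,
\[
Z^{n,\phi}_{i\tau,(i+1)\tau}(x,y)\ge c\,\tau^{-3/2}\qquad\text{for all }i<m,\ |x|\le R+1,\ |x-y|\le10\sqrt\tau .
\]
Chaining through balls of radius $2\sqrt\tau$ along a segment then bounds the infimum from below by $e^{-Cm}$. For $m=\lfloor tn^2\rfloor$ the displayed bound holds surely, because the microscopic potential is bounded. This proves the first claim. For the second, $F^{n,\phi}_T(z)$ is at least a product of $T$ translates of such an infimum with $t=1$. The bound passes to the limits by Fatou's lemma.
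\end{proof}

\begin{lemma}\label{l:conc}
For $|z|\le RT$, we have $\|\log F_T(z)-\E\log F_T(z)\|_{L^p}\le C_{p,R}\sqrt T$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:lower} it suffices to treat $F=F^\delta_T(z)$, uniformly in $\delta$. We use the Gaussian inequality $\|\Phi-\E\Phi\|_{L^p}\le C_p\big\||D\Phi|\big\|_{L^p}$, where $|D\Phi|$ is the Hilbert norm of the Malliavin derivative \cite{Pis86}.

Let $X,X'$ be independent samples of the normalised Feynman--Kac measure defining $F$. Write $\mathbf E_F$ for their expectation and $\mu_s$ for the law of $X_s$. By Young's inequality in time,
\begin{align*}
|D\log F|^2&=\chi\int\frac{dk}{(2\pi)^3}\,|\hat\varphi_\delta(k)|^2\int_0^T\!\!\int_0^Te^{-|k|^2|s-s'|}\hat\mu_s(k)\overline{\hat\mu_{s'}(k)}\,ds\,ds'\\
&\le\mathbf E_F\int_0^TV(X_s-X_s')\,ds,
\end{align*}
where $V=2\chi\,\varphi_\delta*\varphi_\delta*(4\pi|\cdot|)^{-1}\lesssim(|\cdot|+\delta)^{-1}$. By Jensen's inequality the right side is at most $\log\tilde F-2\log F$. Here $\tilde F$ is obtained from $F^2$ by adding the potential $V(X-X')$ to the two walks.

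Add the same potential to the two-walk semigroup $\cT$ on the lattice. Let $r(t)$ be the supremum of the unweighted row sums of the resulting kernel at macroscopic time $t$. By Duhamel's formula and Proposition~\ref{p:bounds}(a),
\[
r(t)\le Ce^{Ct}+C\int_0^te^{Cs}(s\wedge1)^{-1/2}\,r(t-s)\,ds .
\]
Thus $r(t)\le C'e^{C't}$, uniformly in $n$ and $\delta$. Letting $n\to\infty$ as in Section~\ref{s:ident}, Fatou's lemma gives $\E\tilde F\le e^{CT}$. With Lemma~\ref{l:lower}, $|D\log F|^2$ is $O(T)$ in every $L^p$.
\end{proof}

Choose $C_0$ such that $\E\log F_T(0)\ge-C_0T$ and $\|F_T(z)\|_{L^3}\le e^{C_0T-|z|}$. Put
\[
R=2C_0+2,\qquad\Lambda_T=\max_{|z|\le RT}\E\log F_T(z).
\]
Then $|\Lambda_T|\le C_0T$ and $\sum_{|z|>RT}e^{C_0T-|z|}\lesssim e^{\Lambda_T-T}$. Lemma~\ref{l:conc} and a union bound give
\begin{equation}\label{e:free}
T^{-1}\Big(\log\sum_zF_T(z)-\Lambda_T\Big)\to0\quad\text{in probability}.
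\end{equation}

We also need a bound on $H=(\int_{\square_0}\int Z_{0,T}(x,y)^2\,dy\,dx)^{1/2}$. For all $\upsilon>0$ and $m$,
\begin{equation}\label{e:H}
\PP\big(H\ge e^{\Lambda_{T-2}+\upsilon T}\big)\le C_{m,\upsilon}T^{-m}.
\end{equation}
Indeed, cutting at times $1$ and $T-1$ gives $H\le\sum_{w,z}M_wF_{w,z}M'_{w+z}$. Here $F_{w,z}$ is a translate of $F_{T-2}(z)$, and
\[
M_w=\sup_{\square_0\times\square_w}Z_{0,1},\qquad M'_w=\sup_{x\in\square_w}\|Z_{T-1,T}(x,\cdot)\|_{2}.
\]
By Proposition~\ref{p:bounds} and Kolmogorov's criterion, $\|M_w\|_{L^p}\lesssim e^{-|w|}$ and $\|M'_w\|_{L^p}\lesssim1$. The terms with $|w|\vee|z|>R(T-2)$ have total mean $O(e^{\Lambda_{T-2}-T})$. Lemma~\ref{l:conc} and Markov's inequality handle the remaining $O(T^6)$ terms.

\subsection{The lower bound}

Let $z$ attain the maximum in $\Lambda_T$. Force the walk to lie in $\square_{iz}$ at the times $i(T+1)$ and $i(T+1)+1$. This bounds $U^n(N(T+1))$ from below by a product of $N$ factors, each of which is a translate of $\inf_{\square_0\times\square_0}Z^n_{0,1}$ times a translate of $F^n_T(z)$. The space-time shift by $(T+1,z)$ is mixing, because $S_tf\to\int f\,d\nu$ in $L^2(\nu)$. By Theorem~\ref{t:main} and Lemma~\ref{l:lower}, $\E\log F^n_T(z)\to\Lambda_T$. The ergodic theorem now gives, for $|\eps|\le\eps_0(T)$, almost surely
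\begin{equation}\label{e:LB}
\liminf_{t\to\infty}t^{-1}\log U^n(t)\ge\frac{\Lambda_T-C}{T+1}.
\end{equation}

\subsection{The upper bound}

Fix $\upsilon\in(0,1)$ and write $\Lambda=\Lambda_{T-2}$. We take $T$ large, and then $n$ large depending on $T$. Let $H_{i,z}$ be the Hilbert--Schmidt norm of $\one_{\square_z}Z^n_{iT,(i+1)T}$. Split this kernel according to whether the walk stays within distance $T^3$ of its starting point, so that $H_{i,z}\le H^{\rm in}_{i,z}+H^{\rm out}_{i,z}$. Call $(i,z)$ \emph{bad} if $H^{\rm in}_{i,z}>e^{\Lambda+\upsilon T}$. By Theorem~\ref{t:main}, $H_{0,0}$ converges in law to $H$. So by \eqref{e:H}, each $(i,z)$ is bad with probability at most $C_{m,\upsilon}T^{-m}$.

\emph{Step 1: operator bounds.} On non-negative functionals, $\|\Tr[F]\|$ is monotone in $F$, and $\|\Tr[F]\|^2\le\|\Tr[F^2]\|$. We claim that
\begin{equation}\label{e:out}
\|\Tr[H_{0,0}]\|\le e^{CT},\qquad\|\Tr[H_{0,0}^{\rm out}]\|\le e^{\Lambda}.
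\end{equation}
The first bound is Proposition~\ref{p:bounds}(a) with $k=2$. For the second, consider the dyadic subintervals of $[0,T]$, down to the length $\tau_{\min}\in(n^{-2}/2,n^{-2}]$. Suppose that a walk travels farther than $T^3$. Then either its increment over one of these intervals, of length $\tau$, exceeds $T^2\tau^{1/4}$, or it makes more than $n$ jumps in one of the shortest intervals.

Impose one such event on the first of two walks, and cut the semigroup at the ends of that interval. In Proposition~\ref{p:bounds}(a) with a larger $K$, an event of the first kind gains a factor $e^{-T^2\tau^{1/4}/\ell_\tau}$. An event of the second kind gains $e^{-n}$, as the microscopic potential is bounded. Summing over the events,
\[
\|\Tr[(H^{\rm out}_{0,0})^2]\|\le e^{CT}\Big(\sum_\tau\frac T\tau\,e^{-T^2(1\vee\tau^{-1/4})/3}+n^2e^{-n}\Big)\le e^{2\Lambda}.
\]

\emph{Step 2: decoupling.} Let $\mathcal B$ be the event that $(0,0)$ is bad, and put $r=T^7n^2$. We claim that
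\begin{equation}\label{e:dec}
\|S_r\Tr[\one_{\mathcal B}]\|\le q:=C_{m,\upsilon}T^{-m/4}.
\end{equation}
It suffices to bound $\E[\one_{\mathcal B}\,(S_rf)(\xi_0)^2]$ for $\|f\|=1$. The event $\mathcal B$ depends only on $\xi$ in a cube of side $3T^3$ during $[0,T]$. Condition on the stirring process $\varsigma$. Then $\mathcal B$ depends only on $\xi_0|_D$, where $D$ is the set of sites whose trajectories visit this cube by time $T$. Each trajectory is a simple random walk, so Minkowski's inequality gives
\[
\big\||D|\big\|_{L^m}\le\sum_x\PP(x\in D)^{1/m}\le C_m(T^3n)^3 .
\]

Write $S_rf=f'+f''$, where $f'$ is the component spanned by the $\Psi_A$ with $|A\cap D|<m$. By Lemma~\ref{l:apriori},
\[
\E\|f''\|^2\le\E\sum_{A\subset D,\,|A|=m}\|a_AS_rf\|^2\le C_m\,r^{-3m/2}\,\E|D|^m\le C_mT^{-3m/2}.
\]
Given the states outside $D$, the function $f'$ is a polynomial of degree less than $m$ in independent Bernoulli variables. The $L^4$ norm of such a polynomial is at most $C_m$ times its $L^2$ norm \cite[Ch.~10]{OD14}. Hence $\E[\one_{\mathcal B}f'^2\mid\varsigma]\le C_m\PP(\mathcal B\mid\varsigma)^{1/2}$, and \eqref{e:dec} follows.

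\emph{Step 3: coarse graining.} Let $J=T^6+1$, and let $N$ be a multiple of $J$. Call a sequence $z_0=0,z_1,\dots,z_N$ in $\Z^3$ \emph{short} if $\sum|z_{i+1}-z_i|\le T^2N$. There are at most $(CT^6)^N$ short sequences. Their restrictions to the indices $i<N$ in one residue class modulo $J$ take at most $(CT^{24})^{N/J}$ values.

Time intervals in one class are separated by gaps of length at least $T^7$. By \eqref{e:dec} and the Markov property, $l$ given pairs $(i,z_i)$ with distinct indices in one class are all bad with probability at most $q^l$. So the probability that some short sequence has more than $\upsilon N$ bad pairs is at most $J(2CT^{24}q^\upsilon)^{N/J}$. This is summable in $N$ if $m>100/\upsilon$ and $T$ is large.

Decompose $U^n(NT)$ according to the cubes $\square_{z_i}$ visited at the times $iT$. By Proposition~\ref{p:bounds}(a) with $k=1$, the sequences that are not short have total mean at most $e^{(CT-T^2)N}$. Any one sequence contributes at most $n^{3/2}\prod_{i<N}H_{i,z_i}$. Almost surely, for all large $N$ and all short sequences,
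\[
\prod_{i<N}H_{i,z_i}\le\sum_{|I|\le\upsilon N}\ \prod_{i\in I}H_{i,z_i}\prod_{i\notin I}\big(e^{\Lambda+\upsilon T}+H^{\rm out}_{i,z_i}\big).
\]
By \eqref{e:out} and $|\Lambda|\le C_0T$, the right side has mean at most $4^Ne^{(\Lambda+C\upsilon T)N}$. Markov's inequality and the Borel--Cantelli lemma give, almost surely,
\begin{equation}\label{e:UB}
\limsup_{t\to\infty}t^{-1}\log U^n(t)\le\frac{\Lambda_{T-2}+C\log T}T+C\upsilon ,
\end{equation}
for $T\ge T_0(\upsilon)$ and $|\eps|\le\eps_0(T,\upsilon)$.

Comparing \eqref{e:LB} and \eqref{e:UB} for two different values of $T$ yields $\limsup\Lambda_T/T\le\liminf\Lambda_T/T$. So $\lambda=\lim\Lambda_T/T$ exists. It depends only on the law of $Z$, hence only on $\chi$. Theorem~\ref{t:rate} follows from \eqref{e:free}, \eqref{e:LB} and \eqref{e:UB}. \qed

\appendix
\section{Proof of Proposition~\ref{p:const}}\label{s:app}

The values of $c_2$ and $c_3$ follow from \eqref{e:kappa} and $\sum_xp_s(x)^2=p_{2s}(0)$. For $c_4$, put $\Theta(a,b,c)=\sum_xp_a(x)p_b(x)p_c(x)$. By the semigroup property and (K2),
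\[
\bar\Sigma_4(t)=\chi^2(I_1(t)+I_2(t))+O(t^{-1-\theta}),
\]
where
\begin{align*}
I_1(t)&=\int_0^\infty\big[\one_{s\le t}(t-s)\Theta(2t-s,s,s)-t\,p_{2s}(0)p_{2t}(0)\big]\,ds,\\
I_2(t)&=\int_{u+s+v=t}\Theta(2u+s,2v+s,s)\,du\,dv .
\end{align*}
Expanding the symbol of $\Delta$ in the Fourier integrals gives, for arguments at least one,
\[
p_a(0)=(4\pi a)^{-3/2}+O(a^{-5/2}),\qquad\Theta(a,b,c)=\frac{(ab+bc+ca)^{-3/2}}{(4\pi)^3}+O\big((a\wedge b\wedge c)^{-4}\big).
\]
In the region $s\ge t^{9/10}$, the error terms contribute $O(t^{-8/5})$ to $I_1$ and $I_2$.

For $s\le t^{9/10}$, the integrand of $I_1$ is $O(t^{-3/2}s^{-1/2})$ by \eqref{e:taylor}. The integrand of $I_2$ is $O((u+s)^{-3/2}(v+s)^{-3/2})$, which gives the same bound after integration in $u$ at fixed $s$. The leading terms obey these bounds too. This region thus contributes $O(t^{-21/20})$ to either version of the integrals.

By scaling, $I_i(t)=(4\pi)^{-3}A_i/t+O(t^{-21/20})$, where
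\[
A_1=\lim_{h\downarrow0}\Big[\int_h^1\frac{(1-s)\,ds}{(4s-s^2)^{3/2}}-\int_h^\infty\frac{ds}{(4s)^{3/2}}\Big]=-\frac{\sqrt3}4 .
\]
Here we used the primitive $-(s+2)/(4\sqrt{4s-s^2})$ of the first integrand. After the substitution $(u,v)\mapsto(u/s,v/s)$,
\[
A_2=\int_0^\infty\!\!\int_0^\infty\frac{du\,dv}{(4(u+1)(v+1)-1)^{3/2}}=\int_{\sqrt3}^\infty\frac{dw}{1+w^2}=\frac\pi6 .
\]
Therefore $\bar\Sigma_4(t)=\gamma\chi^2/(4t)+O(t^{-1-\theta})$. Integration up to $n^2$ completes the proof. \qed

\end{document}
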